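\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\BX}{\mathbf{X}}
\newcommand{\fka}{\mathfrak{a}}
\newcommand{\fkb}{\mathfrak{b}}
\newcommand{\xcplx}{\BX_{\Gamma_A,\Gamma_B}}
\DeclareMathOperator{\lk}{Lk}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\newtheorem{alphthm}{Theorem}
\renewcommand{\thealphthm}{\Alph{alphthm}}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\title{Hyperbolic coupled link cube complexes in every dimension}
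\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every compact special cube complex has an iterated branched cover that is special, has the same local topology, and has hyperbolic fundamental group. We also show that every compact special cube complex becomes a coupled link cube complex (CLCC) after taking a finite cover and subdividing. Hence in every dimension there are CLCCs that are closed manifolds with hyperbolic fundamental group. This answers a question of Kropholler and Vigolo, whose examples have dimension at most $4$. In odd dimensions our manifolds fibre over the circle. The same method realises every Menger compactum as the boundary of a hyperbolic CLCC group.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Non-positive curvature of a cube complex can be read from its links, but hyperbolicity of its fundamental group cannot. The usual way to guarantee it is to forbid induced $4$-cycles in the links. For manifolds this soon becomes impossible: Januszkiewicz and \'Swi\k{a}tkowski showed that a hyperbolic right angled Coxeter group (RACG) which is a virtual Poincar\'e duality group has dimension at most $4$ \cite[Theorem 2]{JS}.

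Kropholler and Vigolo \cite{KV} introduced a more flexible source of examples. From two coloured simplicial complexes they build a \emph{coupled link cube complex} (CLCC) $\xcplx$, and they prove that its fundamental group is hyperbolic when $\Gamma_A$ and $\Gamma_B$ are pairwise $5$-large. This gives cubulated manifolds with hyperbolic fundamental group up to dimension $4$. They ask whether the dimension of such manifolds is bounded, and whether the same holds for Poincar\'e duality groups \cite[Section 5.3]{KV}. They also ask whether spheres, homology spheres and Menger compacta of high dimension occur as boundaries of CLCCs \cite[Section 1]{KV}.

We answer these questions by removing flats globally, without any local criterion for hyperbolicity. Our main result is the following.

\begin{alphthm}\label{thm:A}
Let $X$ be a compact connected special cube complex. There are a compact connected special cube complex $Y$ with hyperbolic fundamental group and a surjection $Y\to X$ which is a composition of cubical subdivisions, finite covers, and double covers branched along locally convex subcomplexes of codimension $2$.

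Every vertex link of $Y$ is the join of $\lk(q,X)$, for some cube $q$ of $X$, with $a$ cycles of length $8$ and $b$ copies of $\Sph^0$, where $2a+b=\dim q$.
\end{alphthm}

Taking $X$ to be a torus, we obtain:

\begin{alphthm}\label{thm:B}
For every $n\geq2$ there is a special cube complex $M^n$ which is a closed, connected, orientable PL $n$-manifold, and whose fundamental group is hyperbolic with boundary $\Sph^{n-1}$. The manifold $M^n$ is a smooth branched cover of $\TT^n$. If $n$ is odd, it fibres over the circle.
\end{alphthm}

Closed aspherical manifolds with hyperbolic, virtually special fundamental group were already known in all dimensions. They come from arithmetic lattices \cite{HW12} and from the strict hyperbolisation of Charney and Davis \cite{CD,LR}, which also relies on such lattices. Those results cubulate the group, whereas in Theorem~\ref{thm:B} the cube complex is the manifold itself. Compact hyperbolic Coxeter cubes do give cubulated manifolds, but there are none above dimension $5$ \cite{JT}, and we know of no earlier example above that dimension. Our construction uses no arithmetic groups.

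As for fibrations, cusped hyperbolic manifolds fibring over the circle were found in dimension $5$ by Italiano, Martelli and Migliorini \cite{IMM} and in dimension $7$ by Guo \cite{Guo}. In every cohomological dimension at least $3$, Italiano, Migliorini and Ng constructed hyperbolic groups mapping onto $\ZZ$ with finitely presented kernel \cite{IMN}. In Theorem~\ref{thm:B} the fibre is a closed aspherical manifold. We do not claim that $M^n$ carries a Riemannian metric of negative curvature.

A variant of the construction, applied to a product of graphs, gives the next result.

\begin{alphthm}\label{thm:C}
For every $k\geq1$ there is a compact special cube complex of dimension $k+1$ whose fundamental group is hyperbolic with boundary homeomorphic to the $k$-dimensional Menger compactum $\mu^k$.
\end{alphthm}

Dranishnikov realised $\mu^2$ as the boundary of a hyperbolic group \cite{Dr}, and Dymara and Osajda realised $\mu^3$ \cite{DO}. The general problem is recorded in \cite[Section 17]{KB}. To our knowledge it was open for all $k\geq4$.

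All these examples give CLCCs, because CLCCs turn out to be as general as they could be.

\begin{alphthm}\label{thm:D}
Let $X$ be a compact connected special cube complex. There are finite coloured flag complexes $\Gamma_A,\Gamma_B$ such that $\xcplx$ is the cubical subdivision of a finite, possibly disconnected, cover of $X$. Each component of $\xcplx$ equals $\BX_{\Gamma_A,\Lambda}$ for a subcomplex $\Lambda\subseteq\Gamma_B$.
\end{alphthm}

CLCCs of flag complexes are special \cite[Section 3.5]{KV}. So, up to finite index, the fundamental groups of their components are exactly the compact special groups.

\begin{cor}\label{cor:answers}
Connected non-positively curved CLCCs with hyperbolic fundamental group include closed PL manifolds of every dimension. Their boundaries include $\Sph^k$ and $\mu^k$ for all $k\geq1$, and \v{C}ech cohomology $k$-spheres other than $\Sph^k$ for all $k\geq3$. Some of their fundamental groups are commensurable neither to a RACG nor to a lattice in any $\mathrm{SO}(m,1)$.
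\end{cor}

The last assertion was conjectured in \cite[Section 1]{KV}.

\begin{rmk}
The subcomplex $\Lambda$ in Theorem~\ref{thm:D} need not be flag. Each example is therefore both a connected non-positively curved CLCC and a component of a CLCC of flag complexes. We do not prove that the latter can be chosen connected.
\end{rmk}

The idea of destroying flats by branching goes back to Gromov \cite{Gr}. Brady carried it out in dimension $3$ \cite{Br}, and Kropholler used it to lower the rank of flats in other complexes \cite{Kr}. The difficulty in high dimensions is that branching also creates flats, which bounce between nearby components of the branch locus. We sort flats into finitely many types and remove one type at a time. At each step the branch locus is so sparse that the types already removed cannot return. Specialness lets us pull the locus back from a product of two graphs. There a sparse random set meets every flat, because a flat of side $r$ has area $r^2$, while the number of such flats through a point is only exponential in $r$.

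Two natural strengthenings remain open.

\begin{question}
Does Theorem~\ref{thm:A} hold for every compact non-positively curved cube complex? Can the manifolds of Theorem~\ref{thm:B} be chosen locally $\mathrm{CAT}(-1)$?
\end{question}

\subsection{Organisation of the paper}
Section~\ref{sec:prelim} collects facts about special complexes and flats. Section~\ref{sec:branch} contains the branching construction and the proof of Theorem~\ref{thm:A}. The examples, including Theorems~\ref{thm:B} and~\ref{thm:C}, are in Section~\ref{sec:examples}. In Section~\ref{sec:clcc} we prove Theorem~\ref{thm:D}, independently of the branching construction.

\section{Notation and preliminaries}\label{sec:prelim}

\subsection{Special cube complexes}
As in \cite{KV}, cubes are embedded. A non-positively curved cube complex is \emph{special} if its hyperplanes are embedded and two-sided, and
\begin{itemize}
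\item[(S1)] distinct edges at a vertex are dual to distinct hyperplanes;
\item[(S2)] two edges at a vertex that are dual to crossing hyperplanes span a square at that vertex.
\end{itemize}
These properties pass to covers and to the cubical subdivision. A compact complex that is virtually special in the sense of Haglund and Wise has a finite cover satisfying them \cite[Proposition 3.10]{HW08}.

Paths are edge paths, and distances between vertices are measured in the $1$-skeleton. We call a path in a non-positively curved complex $X$ a \emph{geodesic} if its lifts to the universal cover $\widetilde X$ are geodesic, that is, cross no hyperplane twice. A path in a graph is \emph{reduced} if it does not backtrack.

A \emph{U-turn} is a non-geodesic path whose proper subpaths are geodesics. It has the form $e\gamma e'$, where $\gamma$ may be a single vertex and the edges $e,e'$ are dual to the same hyperplane after lifting. Each side of a hyperplane carrier in $\widetilde X$ is convex. Hence a U-turn bounds a \emph{ladder}: a strip of squares $\gamma\times[0,1]$ with first rung $e$ and last rung $e'$. Conversely, a path bounding a ladder is not a geodesic.

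We say that $X$ is \emph{$R$-wide} if no geodesic of length at most $R$ crosses a hyperplane of $X$ twice.

\begin{lem}\label{lem:wide}
For every $R$, a compact connected special cube complex has an $R$-wide finite cover.
\end{lem}
\begin{proof}
Let $K\leq\pi_1(X)$ be the stabiliser of a hyperplane $H$ of $\widetilde X$. It acts cocompactly on $H$, so the elements $g\notin K$ with $gH$ within distance $R$ of $H$ form finitely many double cosets $Kg_tK$. Hyperplane stabilisers of compact special complexes are separable \cite[Sections 6 and 7]{HW08}. Some finite index subgroup $K'\supseteq K$ thus avoids all the $g_t$, and so avoids their double cosets. Do this for one $H$ in each orbit, and take a finite index normal subgroup contained in every $K'$.
\end{proof}

\subsection{Colours and flats}
A \emph{colouring} of a special complex $X$ assigns colours to hyperplanes so that crossing hyperplanes have different colours. For instance, all hyperplanes may be given different colours. An edge has the colour of its hyperplane, and the \emph{type} of a square is the unordered pair $ij$ of colours of its edges. Covers and subdivisions inherit colourings.

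The \emph{dual graph} $\Theta_i$ has an edge for each hyperplane of colour $i$, and a vertex for each component of the union of the cubes with no edge of colour $i$. There is a natural cubical map $\varphi_i\colon X\to\Theta_i$, which collapses exactly the edges of the other colours. When we take the image of a path under $\varphi_i$, we discard the collapsed edges.

\begin{de}
A \emph{flat plane} (resp.\ a \emph{flat of side $G$}) is a cubical map from $\RR^2$ (resp.\ $[0,G]^2$) to $X$ that is injective on each unit square and whose rows and columns are geodesics. Given a set $\CP$ of pairs of colours, it is a \emph{$\CP$-plane} (resp.\ a \emph{$\CP$-flat}) if all its squares have type in $\CP$.
\end{de}

\begin{lem}\label{lem:flats}
Let $X$ be a compact connected coloured special cube complex.
\begin{enumerate}
\item If $X$ has no $\CP$-plane, then for some $G\geq1$ no cover of $X$ has a $\CP$-flat of side $G$.
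\item If $X$ has no $\CP$-plane, then neither has its cubical subdivision $X'$.
\item If $X$ has no flat plane, then $\pi_1(X)$ is hyperbolic.
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) is K\"onig's lemma, since flats in a cover project to flats.

For (2), orient the hyperplanes of $X$. Collapsing the first half of each edge defines a cubical map $X'\to X$. Its lift to universal covers has bounded fibres, and it induces a colour-preserving bijection from the uncollapsed hyperplanes of $\widetilde X'$ to the hyperplanes of $\widetilde X$. A $\CP$-plane in $X'$ therefore gives one in $X$ once the collapsed strips are deleted.

Flats lift to maps that are isometric embeddings on $1$-skeleta. A finite dimensional CAT(0) cube complex is hyperbolic if and only if the side of a square grid embedded in this way is bounded \cite[Theorem 3.3]{Ge}. So (3) follows from (1).
\end{proof}

\section{Sparse branched covers}\label{sec:branch}

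\subsection{Branching a product of two graphs}
Let $\Theta,\Theta'$ be finite connected graphs without loops, and let $P=\Theta\times\Theta'$. The link of a vertex $s=(x,y)$ of $P$ is the complete bipartite graph on the sets $E(x)$, $E(y)$ of edges at $x$ and at $y$.

\begin{de}
A \emph{twist} at $s$ is a function $c\colon E(x)\times E(y)\to\ZZ_2$. It defines a double cover of $\lk(s,P)$, in which $(e,\varepsilon)$ and $(f,\delta)$ are adjacent when $\varepsilon+\delta=c(e,f)$.

Let $\alpha,\beta$ be reduced paths in $\Theta,\Theta'$. The twist $c$ \emph{obstructs} $(\alpha,\beta)$ if $\alpha$ has consecutive edges $e,e'$ meeting at $x$, $\beta$ has consecutive edges $f,f'$ meeting at $y$, and
\[
c(e,f)+c(e,f')+c(e',f)+c(e',f')=1.
\]
In other words, the $4$-cycle $e,f,e',f'$ has no closed lift to the double cover.

A \emph{menu} assigns a possibly empty set of twists to each vertex of $P$. It is \emph{ample} if every pair of reduced paths of length $3$ is obstructed by a twist on the menu.
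\end{de}

Twists and ample menus lift to products of covers of $\Theta$ and $\Theta'$.

We use the Lov\'asz local lemma in the following form \cite[Corollary 5.1.2]{AS}. Suppose that each of finitely many events has probability at most $p$ and is mutually independent of all but at most $d$ of the others. If $\mathrm e\,p\,(d+1)\leq1$, then with positive probability none of them occurs.

\begin{lem}\label{lem:sparse}
Fix an ample menu and an integer $R\geq1$. After replacing $\Theta,\Theta'$ by finite covers of girth greater than $R$, there are a set $S$ of vertices of $P$ and a twist $c_s$ on the menu at each $s\in S$ such that:
\begin{enumerate}
\item distinct vertices of $S$ are at distance greater than $R$;
\item every pair of bi-infinite reduced paths is obstructed by some $c_s$.
\end{enumerate}
These properties persist in further finite covers.
\end{lem}
\begin{proof}
Let $\Delta\geq2$ bound the valence of $P$, and suppose the menu has fewer than $M$ twists at each vertex. These bounds hold in all covers. Put $\ell=2R+4$ and $r=\ell t$, where the integer $t$ is chosen below. Free groups are residually finite, so we can pass to covers of girth greater than $2r$. Reduced paths of length $r$ are then isometrically embedded.

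Let each vertex of $P$ choose, uniformly and independently, either a twist on its menu or a blank. Put $s$ in $S$ if it chooses a twist $c_s$ and every other vertex within distance $R$ of $s$ chooses the blank. Then (1) holds. For a given twist $c$ on the menu at $s$, the event ``$s\in S$ and $c_s=c$'' depends only on the $R$-ball about $s$. Its probability is at least $\eta=M^{-\Delta^{R+1}}$, which does not depend on $t$.

For reduced paths $\alpha,\beta$ of length $r$, let $B(\alpha,\beta)$ be the event that no $c_s$ with $s\in S$ obstructs $(\alpha,\beta)$. Consider the subpaths of length $3$ that start at multiples of $\ell$. For each of the $t^2$ pairs of such subpaths, select a twist on the menu that obstructs it. The selected twists sit at vertices at pairwise distance at least $\ell-1>2R$, so the corresponding events are independent. Hence
\[
\Pr B(\alpha,\beta)\leq(1-\eta)^{t^2}.
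\]
The event $B(\alpha,\beta)$ depends only on the choices made within distance $2r+R$ of the initial vertex of $\alpha\times\beta$. At most $\Delta^{4r+2R+1}$ vertices lie within twice that distance, and each is the initial vertex of at most $\Delta^{2r}$ pairs. So the local lemma applies provided that
\[
\mathrm e\,(1-\eta)^{t^2}\,\Delta^{6\ell t+2R+1}\leq1.
\]
This holds for large $t$. An outcome in which no $B(\alpha,\beta)$ occurs satisfies (2).

Property (2) clearly lifts to covers. So does (1), since the girth bound keeps distinct lifts of a vertex more than $R$ apart.
\end{proof}

\begin{lem}\label{lem:double}
Let $S$ be a set of vertices of $P$, with a twist $c_s$ at each. After passing to finite covers of $\Theta,\Theta'$, there are a square complex $D$ and a cubical map $D\to P$ such that:
\begin{enumerate}
\item it is a double cover over $P\smallsetminus S$;
\item each $s\in S$ has one preimage, whose link is the double cover defined by $c_s$;
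\item it is injective on each hyperplane of $D$.
\end{enumerate}
\end{lem}
\begin{proof}
Remove a small open cone around each $s\in S$ to obtain a complex $P^\circ$. Its edges are the truncated edges of $P$ and the edges of the links $\lk(s,P)$. The twists assign elements of $\ZZ_2$ to the edges of the second kind. For a square $q$ of $P$, let $z(q)$ be the sum of these values over the removed corners of $q$. The twists extend to a $1$-cocycle on $P^\circ$ exactly when $z$ is a coboundary in $P$.

Now $H^2(P;\ZZ_2)=H^1(\Theta;\ZZ_2)\otimes H^1(\Theta';\ZZ_2)$. So $z$ becomes a coboundary when both graphs are replaced by their mod $2$ homology covers. The resulting cocycle defines a double cover of $P^\circ$. Coning off the whole preimage of each $\lk(s,P)$ gives a square complex satisfying (1) and (2).

The hyperplanes of $P$ are copies of $\Theta$ and $\Theta'$ lying in $P^\circ$. After passing to mod $2$ homology covers once more, the double cover is trivial over each of them. This gives (3).
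\end{proof}

\subsection{Construction of the branched cover}\label{ssec:construction}
Let $X$ be a compact connected coloured special cube complex which is $R$-wide, with $R\geq1$. Fix colours $i\neq j$ whose dual graphs have no loops, and an ample menu on $P=\Theta_i\times\Theta_j$.

Apply Lemmas~\ref{lem:sparse} and~\ref{lem:double}. They replace $P$ by a finite cover, and we replace $X$ by a component of the pullback of this cover along $\varphi=(\varphi_i,\varphi_j)$. We keep the notation $\varphi\colon X\to P=\Theta_i\times\Theta_j$ for the lifted map. By wideness,
\begin{equation}\label{eq:reduced}
\varphi_i\text{ and }\varphi_j\text{ send geodesics of length at most }R\text{ to reduced paths.}
\end{equation}

Define $Y$ to be the fibre product $X\times_PD$. It has a cube $(q,w)$ for each cube $q$ of $X$ and each cube $w$ of $D$ lying over $\varphi(q)$. The projection $\pi\colon Y\to X$ maps $(q,w)$ isomorphically onto $q$, so $Y$ inherits a colouring.

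Let $Z=\varphi^{-1}(S)$. It is a union of components of the subcomplex formed by the cubes with no edge of colour $i$ or $j$, so it is locally convex. The map $\pi$ is a double cover over $X\smallsetminus Z$ and is bijective over $Z$. We also write $Z$ for $\pi^{-1}(Z)$. The links of $Y$ can be read from Lemma~\ref{lem:double}:

\begin{itemize}
\item[(L)] At a vertex $y\notin Z$, the map $\pi$ is an isomorphism on links. Suppose $y\in Z$ lies over $s\in S$. Then each vertex $e$ of $\lk(\pi y,X)$ of colour $i$ or $j$ has two lifts $(e,0),(e,1)$, and every other vertex has one. A set of lifts, one for each vertex of a simplex, spans a simplex unless it contains vertices $(e,\varepsilon)$, $(f,\delta)$ of colours $i,j$ with $\varepsilon+\delta\neq c_s(\varphi_ie,\varphi_jf)$. There are no other simplices.
\end{itemize}

\begin{lem}\label{lem:special}
The complex $Y$ is special.
\end{lem}
\begin{proof}
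Pairwise adjacent vertices in a link of $Y$ have distinct colours. They project to pairwise adjacent vertices, which span a simplex. By (L) they span a simplex themselves, so $Y$ is non-positively curved. Its hyperplanes are embedded and two-sided because those of $X$ are.

Let $a,b$ be edges at a vertex of $Y$, and let $a_D,b_D$ be their images in $D$.

Suppose $a,b$ are dual to the same hyperplane. Then $\pi a=\pi b$ by (S1) in $X$. If the colour is neither $i$ nor $j$, then $a=b$ by (L). Otherwise $a_D$ and $b_D$ are edges dual to the same hyperplane of $D$, with the same image in $P$. They coincide by Lemma~\ref{lem:double}(3), so again $a=b$.

Suppose $a,b$ are dual to crossing hyperplanes. Then $\pi a,\pi b$ span a square $q$ by (S2) in $X$. If its type is not $ij$, then $a,b$ span a square by (L). Otherwise the hyperplanes of $a_D$ and $b_D$ cross in some square $w$ of $D$. Two hyperplanes of $P$ cross in at most one square, so $w$ lies over $\varphi(q)$. By Lemma~\ref{lem:double}(3), the sides of $w$ lying over $\varphi(\pi a)$ and $\varphi(\pi b)$ are $a_D$ and $b_D$. Hence $a,b$ span $(q,w)$.
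\end{proof}

\subsection{Removing one type of flat}
We first record how a geodesic of $Y$ can fail to project to a geodesic.

\begin{lem}\label{lem:uturn}
Suppose that the projection of a geodesic of $Y$ contains a U-turn $e\gamma e'$. Then $e$ has colour $i$ or $j$, and $\gamma$ has a vertex in $Z$.
\end{lem}
\begin{proof}
Let $\hat e\hat\gamma\hat e'$ be the corresponding subpath in $Y$, and suppose that the conclusion fails. By (L), each rung of the ladder bounded by $e\gamma e'$ has a unique lift at the corresponding vertex of $\hat\gamma$, and this lift spans a square with the next edge of $\hat\gamma$. So the ladder lifts to a ladder bounded by $\hat e\hat\gamma\hat e'$, which is impossible.
\end{proof}

\begin{prop}\label{prop:step}
In the setting of Subsection~\ref{ssec:construction}, suppose that $X$ has no $\CP$-flat of side $G$ and that $R\geq6G$. Then $Y$ has no $(\CP\cup\{ij\})$-plane.
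\end{prop}
\begin{proof}
\emph{Step 1: a geodesic of $Y$ of length at most $R$ with endpoints in $Z$ has all its vertices in $Z$.}

Otherwise it has a subpath of length at least $2$ that meets $Z$ exactly in its endpoints. By Lemma~\ref{lem:uturn} this subpath projects to a geodesic $\sigma$ of $X$. The endpoints of $\varphi(\sigma)$ lie in $S$ and are at distance at most $R$, so they coincide. By \eqref{eq:reduced}, the paths $\varphi_i(\sigma)$ and $\varphi_j(\sigma)$ are reduced. They are closed and shorter than the girth, so they are constant. Thus $\sigma\subseteq Z$, a contradiction.

\smallskip
\emph{Step 2: $Y$ has no $\CP$-flat of side $3G$.}

Let $F$ be such a flat. By Step 1, the set of vertices of $[0,3G]^2$ that $F$ sends to $Z$ contains every geodesic of the grid between two of its points. It is therefore empty or the vertex set of a subrectangle. If both sides of this rectangle have length at least $G$, it contains a square of side $G$. In every other case there is a square of side $G$ disjoint from it.

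Restrict $F$ to this square. In the first case it has no edge of colour $i$ or $j$, since $S$ contains no two adjacent vertices. In the second case it avoids $Z$. Either way, its rows and columns project to geodesics by Lemma~\ref{lem:uturn}. This gives a $\CP$-flat of side $G$ in $X$, a contradiction.

\smallskip
Now let $F$ be a $(\CP\cup\{ij\})$-plane in $Y$. By Step 2 it has a square of type $ij$. We may assume that the rows contain the colour $i$ and the columns contain the colour $j$. No colour occurs in both directions, because the two colours of a square differ.

\smallskip
\emph{Step 3: $\pi F$ is a flat plane.}

Suppose that a row of $\pi F$ contains a U-turn. After lifting to $\widetilde X$, all rows cross the same sequence of hyperplanes. So every row has a U-turn $e\gamma e'$ in the same position. By Lemma~\ref{lem:uturn}, in each row $e$ has colour $i$ and $\gamma$ meets $Z$. The path $\gamma$ has no edge of colour $j$, as it lies in a row. It has no edge of colour $i$, as it runs along a ladder whose rungs have that colour. So $\varphi(\gamma)$ is a single vertex, which belongs to $S$. Two rows joined by edges of colour $j$ now give two adjacent vertices of $S$, a contradiction. The argument for columns is symmetric.

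\smallskip
\emph{Step 4: $F$ is obstructed.}

Any $G$ consecutive edges of a row include one of colour $i$, for otherwise $\pi F$ would contain a $\CP$-flat of side $G$. Two successive edges of colour $i$ in a row of $\pi F$ thus lie on a geodesic of length at most $G+1\leq R$. By \eqref{eq:reduced}, the rows have as common image under $\varphi_i$ a bi-infinite reduced path $\alpha$. In the same way the columns give a bi-infinite reduced path $\beta$ in $\Theta_j$.

Compose $F$ with $Y\to D$ and delete the collapsed strips, which are those of colours other than $i,j$. The result is a lift to $D$ of the map $\alpha\times\beta\colon\RR^2\to P$. At each vertex of this plane, the $4$-cycle it defines in the link of $P$ therefore has a closed lift to $D$. This contradicts Lemma~\ref{lem:sparse}(2).
\end{proof}

\subsection{Hyperbolisation}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Colour $X$ with finitely many colours. There are no $\emptyset$-planes. We enlarge $\CP$ by one pair at a time, keeping the same set of colours throughout.

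Suppose that the current complex has no $\CP$-plane, and let $ij\notin\CP$. Take the cubical subdivision. By Lemma~\ref{lem:flats} there is a $G$ such that none of its covers has a $\CP$-flat of side $G$. Pass to a $6G$-wide finite cover, using Lemma~\ref{lem:wide}. This cover is the subdivision $X_1'$ of a special complex $X_1$.

Each hyperplane of $X_1$ of colour $i$ is a subcomplex of $X_1'$, and gives a vertex of valence $2$ in the dual graph $\Theta_i$ of $X_1'$. Call these vertices \emph{thin}. Every edge of $\Theta_i$ has exactly one thin endpoint, and the same holds in $\Theta_j$. If $x$ and $y$ are thin, the link of $(x,y)$ is a $4$-cycle, and we put on the menu one twist whose four values sum to $1$. At all other vertices the menu is empty. It is ample, because a path of length $3$ has a thin interior vertex.

Subsection~\ref{ssec:construction} now gives a branched cover, which is special by Lemma~\ref{lem:special} and has no $(\CP\cup\{ij\})$-plane by Proposition~\ref{prop:step}. We keep one component. It surjects onto $X_1'$, since by (L) the maps on links are surjective. Once all pairs have been treated there are no flat planes, and the fundamental group is hyperbolic by Lemma~\ref{lem:flats}(3).

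It remains to follow the links. The barycentre of a $d$-cube $q_1$ of $X_1$ has link $\lk(q_1,X_1)*(\Sph^0)^{*d}$ in $X_1'$. The complex $\lk(q_1,X_1)$ is the link of a simplex in a vertex link of $X_1$. Links in joins are joins of links, and the link of a non-empty simplex in a cycle or in $\Sph^0$ is $\Sph^0$ or empty. So subdividing preserves the form of the links given in the statement. If the barycentre lies in $Z$, the vertices of colours $i,j$ in its link form two of the $d$ new factors $\Sph^0$. By (L), branching replaces their join by a cycle of length $8$. All other links are unchanged.
\end{proof}

\begin{rmk}\label{rmk:vertices}
The branch locus at each step is a union of components of intersections of two hyperplanes of the unsubdivided complex. It avoids the old vertices, so a vertex of $Y$ lying over a vertex $v$ of $X$ has link $\lk(v,X)$.
\end{rmk}

\section{Examples}\label{sec:examples}

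\subsection{PL manifolds}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Cubulate $\TT^n=(\RR/4\ZZ)^n$ by unit cubes and colour it by coordinate directions. Let $p\colon M^n\to\TT^n$ be given by the proof of Theorem~\ref{thm:A}. The vertex links of $M^n$ are joins of cycles and copies of $\Sph^0$, so $M^n$ is a closed PL manifold. The visual boundary of a piecewise Euclidean CAT(0) PL $n$-manifold is homeomorphic to $\Sph^{n-1}$ \cite[Theorem 3b.2]{DJ}.

We claim that after $m$ steps of the construction every point $y$ is the centre of a chart in $\mathbb C^a\times\RR^b$, with $2a+b=n$, in which the map to the torus is
\begin{equation}\label{eq:model}
(z_1,\dots,z_a,t_1,\dots,t_b)\longmapsto p(y)+(z_1^2,\dots,z_a^2,t_1,\dots,t_b)
\end{equation}
after a permutation of the real coordinates of $\TT^n$. We claim also that the $2a$ coordinates of $p(y)$ paired into complex ones are multiples of $2^{-m}$.

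This holds for $m=0$ and passes to covers. By Remark~\ref{rmk:vertices}, the next branch locus is locally the preimage of $\{x_i=u,\ x_j=u'\}$, where $u,u'$ are odd multiples of $2^{-m-1}$. At a point of this locus the coordinates $x_i,x_j$ are therefore unpaired, and the locus is given by, say, $t_1=t_2=0$. The double cover is non-trivial on a meridian, so it replaces $t_1+\sqrt{-1}\,t_2$ by a square root. This proves the claim.

The transition maps between these charts are built from translations, permutations, sign changes, and squares and square roots away from $0$. So the charts form a smooth atlas. It is oriented by requiring $p$ to preserve orientation at regular points.

Let $f=(x_1+\dots+x_n)\circ p\colon M^n\to\RR/4\ZZ$. If $n$ is odd, then $b\geq1$ in every chart \eqref{eq:model}, and $\partial f/\partial t_1=1$. Thus $f$ is a submersion of a closed manifold, and hence a fibre bundle.
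\end{proof}

\subsection{Homology spheres}
Let $Y$ be a compact non-positively curved cube complex with hyperbolic fundamental group $\Pi$. We write $\partial$ for the boundary of $\widetilde Y$, and $\overline Y=\widetilde Y\cup\partial$. The space $\overline Y$ is a compact absolute retract. Contracting along geodesics gives a homotopy $J_t\colon\overline Y\to\overline Y$ with $J_0$ the identity and $J_t(\overline Y)\subseteq\widetilde Y$ for $t>0$.

Bestvina and Mess \cite[Corollaries 1.3 and 1.4]{BM} proved that the reduced \v{C}ech cohomology satisfies $\check H^d(\partial)\cong H^{d+1}(\Pi;\ZZ\Pi)$, and that $\dim\partial$ is the largest $d$ for which this group is non-zero.

Homology sphere links were used to produce exotic boundaries by Davis and Januszkiewicz \cite{DJ}. Theorem~\ref{thm:A} lets us do the same.

\begin{prop}\label{prop:homology}
For every $k\geq3$ there is a compact special cube complex $Y$ which is a homology $(k+1)$-manifold, and whose fundamental group is hyperbolic with boundary a \v{C}ech cohomology $k$-sphere not homeomorphic to $\Sph^k$. If $k\geq4$, then $\pi_1(Y)$ is commensurable neither to a RACG nor to a lattice in any $\mathrm{SO}(m,1)$.
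\end{prop}
\begin{proof}
Let $\Gamma$ be a flag PL triangulation of a homology $k$-sphere that is not simply connected. One can use the Poincar\'e sphere for $k=3$, and \cite{Ke} for $k\geq4$. Let $X$ be the union of the faces of $[0,1]^{V(\Gamma)}$ whose set of directions is a (possibly empty) simplex of $\Gamma$. This complex is special and all its vertex links are $\Gamma$. Apply Theorem~\ref{thm:A} to obtain $Y$.

Each vertex link of $Y$ is a PL sphere or $\Gamma$. Hence $Y$ is a closed aspherical homology manifold, $\pi_1(Y)$ is a Poincar\'e duality group of dimension $k+1$, and $\partial$ has the \v{C}ech cohomology of $\Sph^k$.

By Remark~\ref{rmk:vertices}, some vertex $v$ of $\widetilde Y$ has link $\Gamma$. Poincar\'e duality shows that
\[
H^{k+1}(\overline Y,\overline Y\smallsetminus v)\longrightarrow\check H^{k+1}(\overline Y,\partial)=H_c^{k+1}(\widetilde Y)
\]
is an isomorphism. So the inclusion $\partial\to\overline Y\smallsetminus v\simeq\Gamma$ induces an isomorphism on $k$-th cohomology. A map $\Sph^k\to\Gamma$ lifts to the universal cover of $\Gamma$ and cannot have degree $\pm1$. Thus $\partial$ is not a sphere.

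A lattice in $\mathrm{SO}(m,1)$ that is a hyperbolic group is cocompact or virtually free, so its boundary is a sphere or is totally disconnected. For $k\geq4$, RACGs are excluded by \cite[Theorem 2]{JS}.
\end{proof}

\subsection{Menger compacta}
We use Bestvina's characterisation.

\begin{thm}[\cite{Be}]\label{thm:bestvina}
A compact metrisable space of dimension $k$ is homeomorphic to $\mu^k$ if it is $(k-1)$-connected and locally $(k-1)$-connected, and any two maps from $[0,1]^k$ into it can be uniformly approximated by maps with disjoint images.
\end{thm}

Put $n=k+1$. Let $X_0$ be the product of $n$ copies of the graph with two vertices joined by $2p$ edges, coloured by the factors. We call the hyperplanes of $X_0$ \emph{labels}. In each colour, declare $p$ labels positive and $p$ negative. For large $p$ there is a symmetric $\ZZ_2$-valued function $\kappa$ on pairs of labels of different colours with the following property.

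\begin{itemize}
\item[(E)] Fix a colour $i$, a sign, a set $U$ of at most $2n+1$ labels of colours other than $i$, and a function $\tau\colon U\to\ZZ_2$. Then more than $3n$ labels $b$ of that colour and sign satisfy $\kappa(a,b)=\tau(a)$ for all $a\in U$.
\end{itemize}
Indeed, the number of conditions is polynomial in $p$, and for a uniformly random $\kappa$ each fails with probability exponentially small in $p$.

We treat the pairs $ij$ in turn, as in the proof of Theorem~\ref{thm:A}, but we never subdivide and we use a different menu. Every complex that arises maps to $X_0$, injectively on cubes. So each of its hyperplanes $e$ has a label $\lambda(e)$, and its dual graphs have no loops. At every vertex of $\Theta_i\times\Theta_j$ the menu consists of the twist $(e,f)\mapsto\kappa(\lambda(e),\lambda(f))$ and all twists that differ from it on a single pair. Changing one value on a $4$-cycle changes the sum, so this menu is ample. Lemmas~\ref{lem:wide}, \ref{lem:flats} and~\ref{lem:special} and Proposition~\ref{prop:step} yield a compact connected special complex $Y$ of dimension $n$ with hyperbolic fundamental group.

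\begin{de}
Let $L$ be a finite flag complex with coloured and labelled vertices, where adjacent vertices have different colours and the label determines the colour. We call $L$ \emph{$r$-rich} if every colour $i$ and every set $U$ of at most $r$ vertices with distinct labels have a \emph{witness}. This is a vertex of colour $i$ whose label does not occur in $U$, and which is adjacent to all vertices of $U$ of colour other than $i$.
\end{de}

\begin{lem}\label{lem:rich}
The vertex links of $Y$ are $(2n+1)$-rich, and witnesses can be chosen with either sign.
\end{lem}
\begin{proof}
Fix a vertex of $Y$, and let $E$ be the set of pairs $ij$ at whose step it lies over the branch locus. Applying (L) repeatedly describes its link as follows. The vertices of colour $i$ are the pairs $(a,\varepsilon)$, where $a$ is a label of colour $i$ and $\varepsilon$ is a function $\{j: ij\in E\}\to\ZZ_2$. Vertices $(a,\varepsilon)$ and $(b,\delta)$ of colours $i\neq j$ are always adjacent if $ij\notin E$. If $ij\in E$, they are adjacent exactly when $\varepsilon(j)+\delta(i)=\kappa(a,b)$, except that this rule is reversed for at most one exceptional pair of labels $(a,b)$.

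Given $i$, $U$ and a sign, use (E) to find a label $b$ of that colour and sign with $\kappa(a,b)=\varepsilon(i)$ for all $(a,\varepsilon)\in U$ for which $\varepsilon(i)$ is defined. We can choose $b$ to avoid the labels of $U$ and the at most $n-1$ labels of colour $i$ in exceptional pairs. Then $(b,0)$ is a witness.
\end{proof}

\begin{lem}\label{lem:connected}
A $2m$-rich complex with $m$ colours is $(m-2)$-connected.
\end{lem}
\begin{proof}
For $m=1$ this says that the complex is non-empty. Let $m\geq2$, and fix a vertex $v$ of colour $m$. Start from the closed star of $v$, which is contractible, and add the other vertices one at a time in three rounds. First add those of colour $m$ whose label differs from that of $v$. Then add those of the other colours. Finally add those with the same label as $v$.

Adding $w$ cones off the full subcomplex $L_w$ on the neighbours of $w$ already present. This subcomplex has $m-1$ colours. If it is $(2m-2)$-rich, then it is $(m-3)$-connected by induction, and coning it off preserves $(m-2)$-connectedness.

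So let $U\subseteq L_w$ consist of at most $2m-2$ vertices with distinct labels, and let $i$ differ from the colour of $w$. If $w$ is in the last round, $L_w$ is its whole link, and a witness for $U\cup\{w\}$ will do. Otherwise $U\cup\{v,w\}$ has distinct labels, and we take a witness $u$ for it. The vertex $u$ is adjacent to $w$. If $i\neq m$, it lies in the star of $v$. If $i=m$, then $u$ is in the first round and $w$ is in the second. In both cases $u\in L_w$.
\end{proof}

Fix a vertex $o\in\widetilde Y$. Let $h\colon\widetilde Y\to\RR$ be the combinatorial distance from $o$, extended affinely over cubes. Since $\widetilde Y$ is hyperbolic, $\overline Y$ carries a visual metric $\rho$ \cite[Chapter 11]{CDP}. There are constants $A_0$ and $\nu<1$ such that each cube containing a point of height at least $t$ has $\rho$-diameter at most $A_0\nu^t$.

For a set $\CH$ of hyperplanes of $\widetilde Y$, consider the union of the cubes all of whose edges are dual to members of $\CH$. Let $C(\CH)$ be its component containing $o$. Its links are full subcomplexes of those of $\widetilde Y$, so it is convex. The next lemma uses Bestvina--Brady Morse theory \cite{BB} to push maps out to infinity.

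\begin{lem}\label{lem:push}
There is a constant $A$ with the following property. Suppose that $\CH$ contains all hyperplanes of one sign, and let $C=C(\CH)$. For every metrisable space $K$ of dimension at most $k$ and every map $g\colon K\to C$, there is a map $g_\infty\colon K\to\partial C$ with
\[
\rho\bigl(g(x),g_\infty(x)\bigr)\leq A\nu^{h(g(x))}\qquad\text{for all }x\in K.
\]
\end{lem}
\begin{proof}
The ascending link of a vertex $v$ of $C$ is the full subcomplex of $\lk(v,\widetilde Y)$ on the edges of $C$ along which $h$ increases. The edges at $v$ along which $h$ decreases span a cube, so there is at most one of each colour. Hence the ascending link contains all vertices of the given sign, apart from at most one of each colour. It is $2n$-rich: in Lemma~\ref{lem:rich}, add the missing vertex of colour $i$ to $U$, unless its label already occurs there. By Lemma~\ref{lem:connected} it is $(k-1)$-connected.

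Write $C_{\geq t}=C\cap h^{-1}[t,\infty)$. Starting with $g_0=g$, we construct maps $g_m\colon K\to C_{\geq m-1/2}$.

The space $C_{\geq m-1/2}$ retracts onto the union of $C_{\geq m+1/2}$ with disjoint cones, one for each vertex of height $m$. The base of each cone is a copy of the ascending link, at height $m+1/2$. To see this, take the cubes $q$ that meet the level $m-1/2$ in order of decreasing dimension, and collapse the convex cell $q\cap h^{-1}[m-\frac12,m+\frac12]$ from its free bottom face. Each point stays in a cube containing it.

Compose $g_m$ with this retraction. A $(k-1)$-connected finite polyhedron is an absolute extensor for metrisable spaces of dimension at most $k$ \cite[Chapter V]{Hu}. On the preimage of each cone we can therefore replace the map by one into the base, without changing it on the preimage of the base. This defines $g_{m+1}$.

We have $g_{m+1}(x)=g_m(x)$ if $h(g_m(x))\geq m+1/2$. Every other point moves across at most three cubes, so by at most $3A_0\nu^{m-1/2}$. Thus the maps $g_m$ converge uniformly to a map into $\partial C$, and summing the geometric series gives the estimate.
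\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
We check the hypotheses of Theorem~\ref{thm:bestvina} for $\partial$.

Let $f\colon\Sph^d\to\partial$ with $d\leq k-1$. Since $\overline Y$ is a compact absolute retract, $f$ extends to a map $F$ from the unit ball to $\overline Y$, and the diameter of $F$ can be made to tend to $0$ with that of $f$. Replace $F(x)$ by $J_{\epsilon(1-|x|)}(F(x))$ for a small $\epsilon>0$, so that the open ball maps into $\widetilde Y$. Apply Lemma~\ref{lem:push} to the open ball, with $\CH$ the set of all hyperplanes. As $x$ approaches the sphere, $h(F(x))\to\infty$, so the new map extends $f$ continuously. Hence $\partial$ is $(k-1)$-connected. If $f$ has small diameter, then $F$ stays near $\partial$ and $h\circ F$ is uniformly large. The new filling then has small diameter too, so $\partial$ is locally $(k-1)$-connected.

Given $f_+,f_-\colon[0,1]^k\to\partial$, put $g_\pm=J_\epsilon f_\pm$. Their images lie in a finite connected subcomplex containing $o$. Let $\CH_\pm$ consist of the hyperplanes crossing this subcomplex, together with all hyperplanes of sign $\pm$. Lemma~\ref{lem:push} gives maps into $\partial C(\CH_\pm)$, which converge uniformly to $f_\pm$ as $\epsilon\to0$. If these two boundaries had a common point, the ray from $o$ to it would lie in $C(\CH_+)\cap C(\CH_-)$ by convexity. But this convex subcomplex is crossed by only finitely many hyperplanes, so it is bounded. The two images are therefore disjoint.

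Finally, let $d=\dim\partial$. By the theorem of Bestvina and Mess, $d\leq k$ and $\check H^d(\partial)\neq0$. If $d<k$, then $\partial$ is a $d$-dimensional compactum that is $d$-connected and locally $d$-connected. Such a space is an absolute retract \cite[Chapter V]{Hu}, so it is contractible, a contradiction. Hence $d=k$.
\end{proof}

\section{Special cube complexes as coupled link cube complexes}\label{sec:clcc}

We recall the definition from \cite[Section 3]{KV}. Let $\Gamma_A,\Gamma_B$ be finite simplicial complexes whose vertices are coloured by the same finite set, with adjacent vertices coloured differently. The cubes of $\xcplx$ are the pairs $(\fka,\fkb)$ of possibly empty simplices of $\Gamma_A,\Gamma_B$ that together use every colour. The dimension of such a cube is the number of colours used twice, and its faces are the pairs of this kind contained in it.

Let $X$ be a compact connected special cube complex with hyperplanes $H_1,\dots,H_m$ and base vertex $x_0$. We may assume that $m\geq1$.

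\subsection{A finite quotient of a Coxeter group}
Let $W$ be the RACG with generators $s_1,\dots,s_m$, where $s_i$ and $s_j$ commute when $H_i$ and $H_j$ cross. For $I\subseteq\{1,\dots,m\}$, let $W_I=\langle s_i: i\in I\rangle$, and let $r_I\colon W\to W_I$ be the retraction that kills the other generators. Write $\hat\imath$ for the complement of $\{i\}$, and $l(i)$ for the set of $j$ such that $H_j$ crosses $H_i$.

The group $W$ acts on the right on the vertices of $X$. The generator $s_i$ moves a vertex along the edge dual to $H_i$ at that vertex if there is one, and fixes it otherwise. This is well defined by (S1). If $H_i$ and $H_j$ cross, then (S2) shows that $s_j$ preserves the set of vertices moved by $s_i$, and vice versa, and that the two moves commute. This action is a form of the canonical completion of Haglund and Wise \cite{HW08}; see also \cite{Sh}. Let $N_0$ be its kernel.

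The elements containing an even number of letters $s_i$ form the index $2$ subgroup $W_{\hat\imath}*_{W_{l(i)}}s_iW_{\hat\imath}s_i$. Define a homomorphism $\psi_i$ from this subgroup to $W$ by
\[
\psi_i(a)=a,\qquad\psi_i(s_ias_i)=r_{l(i)}(a)\qquad(a\in W_{\hat\imath}).
\]
Since $W$ is residually finite, it has a finite index subgroup $N$ that lies in $N_0$, in $[W,W]$ and in every $\psi_i^{-1}(N_0)$, and contains no non-trivial commutator $[s_i,s_j]$. We can also take $N$ invariant under all endomorphisms of $W$, by intersecting the kernels of all homomorphisms to a suitable finite group.

Put $Q=W/N$, and let $Q_I$ be the image of $W_I$. The action on vertices, the retractions $r_I$, and the parity $\varepsilon_i$ of the number of letters $s_i$ all descend to $Q$. The retractions show that $Q_I\cap Q_J=Q_{I\cap J}$. Finite quotients that preserve commuting retractions were used in a similar way by Minasyan \cite{Mi}.

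\begin{lem}\label{lem:helly}
Pairwise intersecting left cosets of subgroups of the form $Q_I$ have a common element.
\end{lem}
\begin{proof}
A non-empty intersection of two such cosets is another one. By induction it is enough to treat three cosets $C_I,C_J,C_K$ of $Q_I,Q_J,Q_K$. Choose $x\in C_I\cap C_K$, $xu\in C_I\cap C_J$ and $xuv\in C_J\cap C_K$. Then $u\in Q_I$, $v\in Q_J$ and $uv=r_K(u)r_K(v)$. Since $r_K(u)\in Q_{I\cap K}$ and $r_K(v)\in Q_{J\cap K}$, the element $x\,r_K(u)=xuv\,r_K(v)^{-1}$ lies in all three cosets.
\end{proof}

Say that $i$ is \emph{active} at $g\in Q$ if $s_i$ moves $x_0g$.

\begin{lem}\label{lem:active}
Whether $i$ is active at $g$ depends only on the cosets $gQ_{\hat\imath}$ and $gs_iQ_{\hat\imath}$.
\end{lem}
\begin{proof}
Suppose that $g$ and $gu$ give the same two cosets. Then $u$ is the image of some $a\in W_{\hat\imath}$, and also of $s_ibs_i$ for some $b\in W_{\hat\imath}$. Applying $\psi_i$ to $a^{-1}s_ibs_i\in N$ gives $a^{-1}r_{l(i)}(b)\in N_0$. So $u$ acts on the vertices of $X$ as an element of $W_{l(i)}$. This commutes with $s_i$, and hence preserves the set of vertices that $s_i$ moves.
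\end{proof}

\subsection{The two simplicial complexes}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
Define a cube complex $\widehat X$ with vertex set $Q$. It has a cube with vertex set $gQ_I$ whenever all $i\in I$ are active at $g$ and the hyperplanes $H_i$, $i\in I$, pairwise cross. In that case $Q_I\cong\ZZ_2^I$, and by (S2) and the flag condition the corresponding edges at $x_0g$ span a cube of $X$. So $g\mapsto x_0g$ extends to a cubical map $\widehat X\to X$. It is an isomorphism on links, and hence a finite covering.

We use the $2m$ colours $(i,0)$ and $(i,1)$. Let $\Gamma_A$ be the join of $m$ copies of $\Sph^0$, the $i$-th copy having the colours $(i,0)$ and $(i,1)$.

The vertices of $\Gamma_B$ are the pairs $(i,gQ_{\hat\imath})$. Such a vertex has \emph{index} $i$ and colour $(i,\varepsilon_i(g))$. Two vertices of different indices are adjacent if their cosets intersect. In addition, $(i,gQ_{\hat\imath})$ and $(i,gs_iQ_{\hat\imath})$ are adjacent if $i$ is active at $g$. Let $\Gamma_B$ be the flag complex on this graph.

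Call a simplex of $\Gamma_B$ \emph{complete} if it contains every index. Each cube $q$ of $\widehat X$ gives a complete simplex
\[
\fkb(q)=\{(i,gQ_{\hat\imath}) : 1\leq i\leq m,\ g\text{ a vertex of }q\}.
\]
We claim that $q\mapsto\fkb(q)$ is an isomorphism from the poset of cubes to the poset of complete simplices.

By Lemma~\ref{lem:helly}, a simplex with exactly one vertex of each index equals $\fkb(g)$ for some $g\in Q$. This $g$ is unique, since $\bigcap_iQ_{\hat\imath}$ is trivial. Now let $\fkb$ be any complete simplex, let $I$ be the set of indices it contains twice, and choose $g$ with $\fkb(g)\subseteq\fkb$. For $i\in I$, exchanging the vertex of index $i$ gives a face $\fkb(g')$ with $g'\neq g$ and $g^{-1}g'\in Q_{\{i\}}$. So $g'=gs_i$. The two vertices of index $i$ are adjacent, so $i$ is active at $g$ by Lemma~\ref{lem:active}. For distinct $i,j\in I$, making both exchanges in either order gives $gs_is_j=gs_js_i$. By the choice of $N$, the hyperplanes $H_i$ and $H_j$ cross. Thus $gQ_I$ is a cube and $\fkb=\fkb(gQ_I)$. The vertices of this cube correspond to the minimal complete faces of $\fkb$, and the claim follows.

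A cube $(\fka,\fkb)$ of $\xcplx$ is determined by $\fkb$ and its face $\fkb_0$ on the colours that $\fka$ does not use. By the definition of $\Gamma_A$, the faces $\fkb_0$ that occur are exactly the complete ones. The cubes of $\xcplx$ therefore correspond to nested pairs $q_0\subseteq q$ of cubes of $\widehat X$, and their faces correspond to the pairs nested between these. This is the cubical subdivision of $\widehat X$.

Finally, given a component of $\widehat X$, let $\Lambda$ be the union of the simplices $\fkb(q)$ over its cubes $q$. The complete faces of $\fkb(q)$ come from faces of $q$. So $\BX_{\Gamma_A,\Lambda}$ is the subdivision of that component.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:answers}]
Apply Theorem~\ref{thm:D} to a circle and to the complexes of Theorems~\ref{thm:B} and~\ref{thm:C} and Proposition~\ref{prop:homology}. All the properties concerned are preserved by finite covers and by subdivision.
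\end{proof}

\end{document}
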